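\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bh}{\widehat{b}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Nonpositively curved surfaces with no smooth local isometric embedding in $\re^{3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}

We study the local isometric embedding problem in $\re^{3}$ for smooth two-dimensional metrics with nonpositive Gaussian curvature. Embeddings are known to exist near points where the curvature is negative or vanishes to finite order.

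We prove that the problem has a negative answer in general. There are smooth metrics, with curvature strictly negative except at one point, such that no neighborhood of that point has an isometric immersion in $\re^{3}$ of class $C^{\infty}$, or even of class $C^{40}$. The same obstruction applies to the degenerate hyperbolic Monge--Amp\`ere equation and to graphs with prescribed curvature.

These examples are typical: they form a residual subset of the nonpositively curved conformal metrics whose curvature vanishes to infinite order at the given point. The proof uses parametric resonance to trap the high frequencies of a hypothetical embedding.

\vspace{3ex}

\noindent{\bf Mathematics Subject Classification 2020:} 53C42 (53A05, 35L80, 35A01, 35J96).

\end{abstract}

\section{Introduction}

The subject of this paper is the system
\begin{equation}
dX\cdot dX=g,
\label{eqn:iso}
\end{equation}
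where $g$ is a smooth Riemannian metric defined near the origin of $\re^{2}$, and the unknown $X$ takes its values in $\re^{3}$. Throughout, smooth means $C^{\infty}$. The \emph{local isometric embedding problem} asks whether (\ref{eqn:iso}) has a smooth solution near the origin. A weaker form asks for a solution of class $C^{m}$ for each finite $m$, in a neighborhood that may depend on $m$. The question goes back to Schl\"afli, and appears in the problem lists~\cite{yau,ghomi}. The monograph~\cite{HH} describes its history.

Each component of $X$ solves an equation of Monge--Amp\`ere type, the Darboux equation. It is elliptic where the Gaussian curvature $K$ is positive and hyperbolic where $K$ is negative. We work under the \emph{weak hyperbolicity assumption}
\begin{equation}
K\leq 0.
\label{hp:K}
\end{equation}
We first review what is known, with and without this assumption.

\paragraph{\textmd{\textit{Existence results}}}

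The cases where $g$ is analytic or $K(0)\neq 0$ are classical, and solutions of class $C^{1}$ always exist by the Nash--Kuiper theorem~\cite{kuiper}. The degenerate problem was solved by C.-S.~Lin when $K\geq 0$ in~\cite{lin85}, and when $K$ has nonzero gradient in~\cite{lin86}. Some more degenerate changes of sign are treated in~\cite{HK}. Under assumption (\ref{hp:K}), Q.~Han, J.-X.~Hong and C.-S.~Lin~\cite{HHL} proved existence under a condition on the zero set of a derivative of $K$, which covers zeros of finite order (see also~\cite{HH}). Table~\ref{table:known} collects these results.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|l|}
\hline
$K(0)\neq 0$ & smooth solutions\\
\hline
$K(0)=0$ and $DK(0)\neq 0$ & $C^{m}$ solutions for every $m$\\
\hline
$K\geq 0$ & $C^{m}$ solutions for every $m$\\
\hline
$K\leq 0$, zero of finite order & $C^{m}$ solutions for every $m$\\
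\hline
\end{tabular}
\caption{Behavior of the curvature vs local solvability of (\ref{eqn:iso})}
\label{table:known}
\end{table}

\paragraph{\textmd{\textit{Nonexistence results}}}

A.~V.~Pogorelov~\cite{pog} found a metric of class $C^{2,1}$ with no local embedding of class $C^{2}$. A smooth counterexample was announced by N.~Nadirashvili and Y.~Yuan in the preprint~\cite{NY02}. Their published article~\cite{NY08} concerns only metrics of class $C^{2,1}$, and later works such as~\cite{HK,ghomi} regard the smooth problem as open. M.~Khuri~\cite{khuri} constructed smooth Monge--Amp\`ere equations, of degenerate hyperbolic and of mixed type, with no local $C^{3}$ solution, but this did not settle the problem for (\ref{eqn:iso}).

\paragraph{\textmd{\textit{Nonpositive curvature with zeros of infinite order}}}

We show that Lin's theorem for $K\geq 0$ has no counterpart for $K\leq 0$. Among the metrics that satisfy (\ref{hp:K}) and whose curvature vanishes to infinite order at the origin, the generic one has $K<0$ elsewhere, and admits no solution to (\ref{eqn:iso}) of class $C^{40}$ near the origin. Thus both forms of the problem have a negative answer. The point that we claim as new, to the best of our knowledge, is that this happens under the sign condition (\ref{hp:K}), where the equation has no elliptic region, and even when $K$ has a single zero.

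\paragraph{\textmd{\textit{Overview of the technique -- From asymptotic to generic obstructions}}}

We borrow the strategy that M.~Ghisi and M.~Gobbino use in~\cite{GG} for the derivative loss of the linear equation $u''+c(t)Au=0$. They perturb a dense set of simple coefficients by small resonant oscillations, depending on a large parameter, which violate a given estimate in the limit. Baire's theorem then turns these ``asymptotic activators'' into a residual set of counterexamples. We use the same scheme and the same resonant block, which originates in the work of F.~Colombini, E.~De~Giorgi and S.~Spagnolo~\cite{dgcs}.

Resonance has long been known to produce ill-posed weakly hyperbolic Cauchy problems~\cite{CS82,tarama}. With rough coefficients it also produces linear equations without local solutions~\cite{CS89} and localized waves~\cite{CZ}. Our problem has two further difficulties. There are no initial data, so a solution is free to avoid the growing modes. Moreover, the linearized equation depends on the unknown solution, whose high frequencies may be far larger than those of the metric.

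\paragraph{\textmd{\textit{Overview of the technique -- Traps}}}

Here is the heuristic picture. Near a point where the second fundamental form has rank one, the linearized Darboux equation resembles
\[
u_{tt}-(k\,u_{x})_{x}=f,
\]
where $k$ is comparable to $-K$. We choose $k=a(t,x)\,b(nt)$, where $a$ is a small bump and $b$ is the resonant block. If $\xi$ is the frequency in $x$, resonance occurs where $\xi^{2}a(t,x)\approx n^{2}$. There every mode grows exponentially in one of the two directions of $t$, and so a bounded solution must be very small. This set acts as a wall in phase space, and the part of $u$ above the wall solves the equation by itself.

Away from the center of the bump the wall rises to enormous frequencies. Hence the part above it is tiny there, provided that $u$ has a fixed number of bounded derivatives. We now read the equation as an evolution in $x$. The trapped part is at rest both before and after the bump, which is impossible if a concentrated source $f$ emits a wave in between.

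The source has to be small in $C^{j}$ for a large $j$, so at first it is hidden by the nonlinear errors. For this reason we superpose finitely many walls, each of which raises the size of the errors to the power $3/2$. This step is an elementary version of the paralinearization idea of J.-M.~Bony~\cite{bony}.

\paragraph{\textmd{\textit{Related problems and future perspectives}}}

The number 40 comes from crude estimates. We do not decide whether smooth metrics with $K\leq 0$ always have local embeddings of class $C^{2}$ or $C^{3}$. Our method also says nothing about $C^{\infty}$ embeddings when $K\geq 0$.

\paragraph{\textmd{\textit{Structure of the paper}}}

Section~\ref{sec:statements} contains the statements. Section~\ref{sec:energy} deals with the linearized equation and its energy estimate. The counterexamples are constructed in Section~\ref{sec:counter}, and the corollaries are deduced in Section~\ref{sec:cor}.

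\section{Statements}\label{sec:statements}

\subsection{Notations and main result}

Points of the plane are denoted by $q=(t,x)$, and $B_{r}$ is the open disc of radius $r$ centered at the origin. The symbols $D$ and $\Delta$ refer to the Euclidean structure, and $D^{l}$ stands for derivatives of order $l$. We write $\|u\|_{m}$ for the norm in $W^{m,\infty}$, and $|u|_{2}:=|u|+|Du|+|D^{2}u|$ for the pointwise quantity.

In isothermal coordinates a metric and its curvature take the form
\[
g_{\varphi}=e^{2\varphi}(dt^{2}+dx^{2}),
\qquad\qquad
K=-e^{-2\varphi}\Delta\varphi.
\]

\begin{defn}[Classes of metrics]
Let $Z\subseteq B_{1}$ be a nonempty compact set with empty interior. We denote by $\M(Z)$ the set of all $\varphi\in C^{\infty}(\overline{B_{1}})$ such that $\Delta\varphi\geq 0$ everywhere, and $\Delta\varphi$ vanishes on $Z$ with all its derivatives.
\end{defn}

This set is closed in the Fr\'echet space $C^{\infty}(\overline{B_{1}})$, so Baire's theorem applies to it.

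\begin{thm}[Generic nonexistence]\label{thm:main}
Let $Z$ be as above, and let $E_{0}:\re^{2}\to(0,+\infty)$ be smooth. Then every $\varphi$ in a residual subset of $\M(Z)$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Negative curvature).} The curvature of $g_{\varphi}$ is strictly negative outside $Z$.
\item \emph{(No isometric immersion).} If an open set $U\subseteq B_{1}$ intersects $Z$, then $(U,g_{\varphi})$ has no isometric immersion of class $C^{40}$ in $\re^{3}$.
\item \emph{(No solution to the Monge--Amp\`ere equation).} If an open set $U\subseteq B_{1}$ intersects $Z$, then no $z\in C^{40}(U)$ satisfies $\det D^{2}z=-E_{0}(Dz)\,\Delta\varphi$.
\end{enumerate}
\end{thm}

\subsection{Some examples}

The smallest choice of $Z$ answers the question of the introduction.

\begin{cor}\label{cor:point}
There are smooth metrics on $\overline{B_{1}}$, arbitrarily close to the Euclidean one in $C^{\infty}$, such that $K<0$ outside the origin and no neighborhood of the origin has an isometric immersion of class $C^{40}$ in $\re^{3}$.
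\end{cor}

The set of bad points can also be prescribed, and it can have positive measure.

\begin{cor}\label{cor:set}
Let $Z\subseteq B_{1}$ be a nonempty compact set with empty interior. There is a smooth metric on $B_{1}$ with $K\leq 0$ such that a point has a neighborhood with a smooth isometric embedding in $\re^{3}$ if and only if it does not belong to $Z$.
\end{cor}

The last example concerns graphs with prescribed curvature.

\begin{cor}\label{cor:graph}
There is a smooth function $\kappa$ on $B_{1}$, negative outside the origin, such that neither of the equations
\[
\det D^{2}z=\kappa,
\qquad\qquad
\det D^{2}z=\kappa\,(1+|Dz|^{2})^{2}
\]
has a solution of class $C^{40}$ in a neighborhood of the origin.
\end{cor}

\subsection{Comments}

\begin{rmk}[Role of the assumptions]
By Table~\ref{table:known}, the curvature in Corollary~\ref{cor:point} has to vanish at the origin, and it has to do so to infinite order. The corollary becomes false if $K<0$ is replaced by $K>0$. It also becomes false if $C^{40}$ is replaced by $C^{1}$.
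\end{rmk}

\begin{rmk}[Planar points]
We make no assumption on the second fundamental form of the immersion, which could vanish to infinite order on $Z$. The nondegeneracy needed in the proof is forced at nearby points by a holonomy argument.
\end{rmk}

\section{Energy estimates for the linearized equation}\label{sec:energy}

We treat statements~(2) and~(3) of Theorem~\ref{thm:main} together, through the equation
\begin{equation}
F_{\varphi}(z):=\det H+E\,\Delta\varphi=0.
\label{eqn:F}
\end{equation}
The symmetric matrix $H$ and the function $E$ are given by one of the following choices:
\begin{align*}
&\text{(D)} && H=D^{2}z-D\varphi\otimes Dz-Dz\otimes D\varphi+(D\varphi\cdot Dz)\,\mathrm{Id}, && E=e^{2\varphi}-|Dz|^{2},\\
&\text{(MA)} && H=D^{2}z, && E=E_{0}(Dz).
\end{align*}
In both cases $F_{\varphi}(z)$ is a smooth function of $(\varphi,D\varphi,\Delta\varphi,Dz,D^{2}z)$.

Case (D) is the Darboux equation. Indeed, $H$ is the Hessian $\nabla^{2}z$ with respect to $g=g_{\varphi}$, and
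\begin{equation}
e^{-4\varphi}F_{\varphi}(z)=\det(g^{-1}\nabla^{2}z)-K\,(1-|\nabla z|_{g}^{2}).
\label{eqn:darboux}
\end{equation}
Let $X$ be an isometric immersion with unit normal $N$ and second fundamental form $\II$, and let $z=X\cdot N_{0}$ for a constant unit vector $N_{0}$. Then $\nabla^{2}z=(N\cdot N_{0})\,\II$ and $(N\cdot N_{0})^{2}=1-|\nabla z|_{g}^{2}$. Hence $F_{\varphi}(z)=0$ by the Gauss equation.

The divergence structure in the next lemma is classical in the theory of infinitesimal bendings.

\begin{lemma}[Linearized operator]\label{lemma:lin}
Let $z\in C^{4}$ solve (\ref{eqn:F}) in a disc where $E>0$ and $H_{xx}\neq 0$, and let $L$ be the linearization of $F_{\varphi}$ at $z$. Set
\[
k:=\Delta\varphi,\qquad v:=-H_{tx}/H_{xx},\qquad Y:=\partial_{t}+v\,\partial_{x}.
\]
Set $\mu:=\pm e^{\varphi}E^{-3/2}$ in case (D) and $\mu:=\pm 1/E$ in case (MA), with the sign of $H_{xx}$. Then
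\begin{equation}
\mu\,Lu=(Y+v_{x})(\mu H_{xx}\,Yu)-\partial_{x}\left(\frac{k\mu E}{H_{xx}}\,u_{x}\right).
\label{eqn:L}
\end{equation}
\end{lemma}

\begin{proof}
Let $H^{*}$ be the cofactor matrix of $H$. We first show that
\begin{equation}
\mu\,Lu=\operatorname{div}(\mu H^{*}Du).
\label{eqn:div}
\end{equation}

In case (MA) we have $Lu=H^{*}:D^{2}u+k\,DE_{0}(Dz)\cdot Du$. The rows of $H^{*}$ are divergence free, and $H^{*}H=-kE\,\mathrm{Id}$ gives $H^{*}D\mu=\mu k\,DE_{0}(Dz)$. This proves (\ref{eqn:div}).

In case (D) we use the tensor $\mathcal{T}:=(\Delta_{g}z)g-\nabla^{2}z$, whose contravariant components are $e^{-4\varphi}H^{*}$, and the function $y:=1-|\nabla z|_{g}^{2}=e^{-2\varphi}E$. From (\ref{eqn:darboux}) we get
\[
e^{-4\varphi}Lu=\langle\mathcal{T},\nabla^{2}u\rangle_{g}+2K\langle\nabla z,\nabla u\rangle_{g}.
\]
The Ricci identity gives $\operatorname{div}_{g}\mathcal{T}=-K\nabla z$, and the equation gives $\mathcal{T}\nabla y=-2Ky\nabla z$. Therefore
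\[
\operatorname{div}_{g}(y^{-3/2}\,\mathcal{T}\nabla u)=y^{-3/2}e^{-4\varphi}Lu,
\]
which in coordinates is (\ref{eqn:div}).

Finally, the entries of $H^{*}$ are $H^{*}_{tt}=H_{xx}$, $H^{*}_{tx}=vH_{xx}$ and $H^{*}_{xx}=v^{2}H_{xx}-kE/H_{xx}$. Substituting them in (\ref{eqn:div}) yields (\ref{eqn:L}).
\end{proof}

We can straighten $Y$ by means of its flow. Let $x=x(t,p)$ solve $x_{t}=v(t,x)$ with $x(0,p)=p$, and let $J:=x_{p}$, so that $J_{t}=v_{x}J$. In the coordinates $(t,p)$, identity (\ref{eqn:L}) becomes
\begin{equation}
J\mu\,Lu=\partial_{t}(\alpha u_{t})-\partial_{p}(\beta u_{p}),
\qquad
\alpha:=J\mu H_{xx},
\qquad
\beta:=\frac{k\mu E}{JH_{xx}}.
\label{eqn:L-p}
\end{equation}
We estimate this operator with $p$ as the evolution variable.

\begin{lemma}[Sideways energy estimate]\label{lemma:energy}
Let $\alpha$ and $\beta$ be positive $C^{1}$ functions on a closed rectangle of the $(t,p)$ plane, with $|\alpha_{p}|\leq 2A\alpha$ and $|\beta_{p}|\leq 2A\beta$. Let $W\in C^{2}$ be supported in the interior of the rectangle, and set
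\[
G:=\partial_{t}(\alpha W_{t})-\partial_{p}(\beta W_{p}),
\qquad
\En(p):=\left(\int(\alpha W_{t}^{2}+\beta W_{p}^{2})\,dt\right)^{1/2}.
\]
Then, for $p_{1}$ and $p_{2}$ in either order,
\[
\En(p_{2})\leq e^{A|p_{2}-p_{1}|}\left(\En(p_{1})+\left|\int_{p_{1}}^{p_{2}}\|\beta^{-1/2}G\|_{L^{2}(dt)}\,dp\right|\right).
\]
\end{lemma}

\begin{proof}
An integration by parts in $t$ gives
\[
(\En^{2})'=\int(\alpha_{p}W_{t}^{2}-\beta_{p}W_{p}^{2}-2GW_{p})\,dt.
\]
Hence $|(\En^{2})'|\leq 2A\En^{2}+2\En\,\|\beta^{-1/2}G\|_{L^{2}(dt)}$, and Gronwall's lemma applies.
\end{proof}

\section{Counterexamples}\label{sec:counter}

We fix a function $\chi\in C^{\infty}_{c}(B_{1})$ with $0\leq\chi\leq 1$ and $\chi=1$ in $B_{1/2}$.

\subsection{Asymptotic and generic obstructions}

\begin{defn}[Admissible solutions]
A solution $z$ to (\ref{eqn:F}) in $B_{r}$ is \emph{$\Lambda$-admissible} if
\[
\|z\|_{40}\leq\Lambda,\qquad E(0)\geq 1/\Lambda,\qquad |H_{xx}(0)|\geq 1/\Lambda.
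\]
\end{defn}

The following families play the role that asymptotic activators have in~\cite{GG}. We call $k_{\lambda}$ the \emph{trap} and $h_{\lambda}$ the \emph{source}.

\begin{prop}[Asymptotic obstructions]\label{prop:trap}
For every integer $j\geq 20$ there are functions $k_{\lambda},h_{\lambda}\in C^{\infty}(\re^{2})$, defined for large $\lambda$, with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The functions $k_{\lambda}$ and $k_{\lambda}+\Delta h_{\lambda}$ are positive, and $h_{\lambda}$ is supported in $B_{1/\lambda}$. Moreover $\|k_{\lambda}\|_{l}\leq C_{l}\lambda^{l-2}$ for all $l\geq 0$, and $\|k_{\lambda}\|_{j}+\|h_{\lambda}\|_{j}\to 0$ as $\lambda\to+\infty$.
\item Let $r$ and $\Lambda$ be positive. Let $\varphi_{\lambda}\in C^{\infty}(B_{r})$ satisfy
\begin{equation}
\Delta\varphi_{\lambda}=k_{\lambda},\qquad
\|\varphi_{\lambda}\|_{j}\leq C,\qquad
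\|\varphi_{\lambda}\|_{l+2}\leq C_{l}\lambda^{l}\quad\forall l\geq 0,
\label{hp:phi}
\end{equation}
with constants independent of $\lambda$. Then, in both cases (D) and (MA), the equation $F_{\varphi_{\lambda}+h_{\lambda}}(z)=0$ has no $\Lambda$-admissible solution in $B_{r}$ when $\lambda$ is large enough.
\end{enumerate}
\end{prop}

We first deduce the main theorem, and then devote the rest of the section to the proposition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal{N}$ be the convolution with $(2\pi)^{-1}\log|q|$. For $f\in C^{\infty}_{c}(B_{2})$ we have $\Delta\mathcal{N}f=f$, and $\|\mathcal{N}f\|_{l}\leq C\|f\|_{l}$ in $B_{1}$ for every $l$.

For a compact set in $\overline{B_{1}}\setminus Z$, the condition that $\Delta\varphi>0$ on that set is open in $\M(Z)$. It is also dense, because we can add to $\varphi$ a small multiple of $\mathcal{N}f$, where $f\geq 0$ is positive on the compact set and vanishes near $Z$. Hence property~(1) is residual.

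Now let $U$ be an open disc with rational center and radius, with $\overline{U}\subseteq B_{1}$ and $U\cap Z\neq\emptyset$, and let $\Lambda$ be a positive integer. In case (D), let $\mathcal{F}$ be the set of $\varphi\in\M(Z)$ such that $(U,g_{\varphi})$ has an isometric immersion $X$ with $\|X\|_{40}\leq\Lambda$. In case (MA), we ask instead for a solution $z$ in $U$ with $\|z\|_{40}\leq\Lambda$, and we set $\II:=D^{2}z$.

Each $\mathcal{F}$ is closed by the Arzel\`a--Ascoli theorem. Every $\varphi$ that violates~(2) or~(3) lies in one of these countably many sets. It is therefore enough to reach a contradiction from the assumption that $\mathcal{F}$ has an interior point $\varphi$.

\paragraph{\textmd{\textit{Reduction to a flat annulus}}}

Take $q_{*}\in U\cap Z$. Since $\Delta\varphi$ vanishes to infinite order at $q_{*}$, the functions $f_{s}:=\chi((q-q_{*})/s)\,\Delta\varphi$ tend to zero in $C^{\infty}$ as $s\to 0^{+}$. For small $s$, the function $\varphi-\mathcal{N}f_{s}$ is thus an interior point of $\mathcal{F}$, and it is harmonic near $q_{*}$. As $Z$ has empty interior, it is harmonic near some closed disc $\mathcal{D}\subseteq U\setminus Z$.

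We add the potential of a small nonnegative bump supported in the interior of $\mathcal{D}$. This gives an interior point $\varphi_{*}$ of $\mathcal{F}$ such that
\[
\Delta\varphi_{*}=0\ \text{ near }\partial\mathcal{D},
\qquad\qquad
0<\int_{\mathcal{D}}\Delta\varphi_{*}<\pi.
\]
We fix $j\geq 20$ so that $\mathcal{F}$ contains all elements of $\M(Z)$ that are close enough to $\varphi_{*}$ in $C^{j}$.

\paragraph{\textmd{\textit{Nondegenerate points}}}

Let $\varphi\in\M(Z)$ be close to $\varphi_{*}$ in $C^{j}$, and let $X$ or $z$ be any corresponding solution with norm at most $\Lambda$. We claim that, at some point of $\partial\mathcal{D}$, some entry of $\II$ has modulus at least $4c_{0}$, where $c_{0}>0$ depends neither on $\varphi$ nor on the solution.

In case (D), parallel transport around $\partial\mathcal{D}$ is a rotation by the angle $\pm\int_{\mathcal{D}}\Delta\varphi$. If $V$ is a parallel unit field along a parametrization $q(s)$ of $\partial\mathcal{D}$, then the derivative of $dX(V)$ is $\II(V,q')N$. Therefore
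\[
2\sin\left(\frac{1}{2}\int_{\mathcal{D}}\Delta\varphi\right)\leq C\max_{\partial\mathcal{D}}|\II|.
\]
In case (MA), Stokes' theorem gives
\[
\int_{\mathcal{D}}E_{0}(Dz)\,\Delta\varphi=\left|\int_{\partial\mathcal{D}}z_{t}\,dz_{x}\right|\leq C\max_{\partial\mathcal{D}}|\II|.
\]
The claim follows in both cases.

If $\varphi$ is close enough to $\varphi_{*}$, then $|\det\II|\leq c_{0}^{2}$ on $\partial\mathcal{D}$. So at the point just found a diagonal entry of $\II$ has modulus at least $2c_{0}$. The Lipschitz constant of $\II$ is uniformly bounded. Hence we can fix two disjoint finite sets $\Sigma_{x},\Sigma_{t}\subseteq\partial\mathcal{D}$, independent of $\varphi$ and of the solution, such that
\begin{equation}
\max_{\Sigma_{x}}|\II_{xx}|\geq c_{0}
\qquad\text{or}\qquad
\max_{\Sigma_{t}}|\II_{tt}|\geq c_{0}.
\label{eqn:net}
\end{equation}

\paragraph{\textmd{\textit{Insertion of the traps}}}

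Choose $r>0$ so that the closed discs of radius $2r$ centered at the points of $\Sigma_{x}\cup\Sigma_{t}$ are disjoint, lie in $U\setminus Z$, and do not meet the support of $\Delta\varphi_{*}$. At each point of $\Sigma_{x}$ we center a copy of $\chi(q/(2r))\,k_{\lambda}(q)$ and a copy of $h_{\lambda}$. At each point of $\Sigma_{t}$ we do the same with $t$ and $x$ interchanged. Let $\widetilde{k}_{\lambda}$ and $\widetilde{h}_{\lambda}$ be the sums of these copies, and let
\[
\varphi_{\lambda}:=\varphi_{*}+\mathcal{N}\widetilde{k}_{\lambda}.
\]

By statement~(1) of Proposition~\ref{prop:trap}, for large $\lambda$ the function $\varphi_{\lambda}+\widetilde{h}_{\lambda}$ belongs to $\M(Z)$, and it tends to $\varphi_{*}$ in $C^{j}$. It therefore lies in $\mathcal{F}$, and its solution satisfies (\ref{eqn:net}) at some point $q_{1}$. In case (D) we set $z:=X\cdot N(q_{1})$, so that $E=e^{2(\varphi_{\lambda}+\widetilde{h}_{\lambda})}$ and $H=\II$ at $q_{1}$.

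We move $q_{1}$ to the origin and, if $q_{1}\in\Sigma_{t}$, we interchange the variables (and the arguments of $E_{0}$). Then $\varphi_{\lambda}$ satisfies (\ref{hp:phi}) in $B_{r}$, and $z$ is a $\Lambda'$-admissible solution with $\Lambda'$ independent of $\lambda$. There are finitely many choices of $q_{1}$, so this contradicts statement~(2) of Proposition~\ref{prop:trap}.
\end{proof}

\subsection{Building block and definition of the traps}

The coefficient in the next lemma is the one used in~\cite{dgcs,GG}. Those papers exploit the growth of a solution. We exploit the resulting invertibility of the operator.

\begin{lemma}[Basic block]\label{lemma:block}
For $\tau\in(0,1/8]$ let
\[
b_{\tau}(s):=1-2\tau\sin(2s)-\tau^{2}\sin^{4}s.
\]
Then $|b_{\tau}-1|\leq 3\tau$. Moreover, there is a constant $A(\tau)$ such that, for all $n>0$ and $y\in C^{2}_{c}(\re)$,
\[
\sup\left(n^{2}|y|+n|y'|+|y''|\right)\leq A(\tau)\sup\left|y''+n^{2}b_{\tau}(nt)\,y\right|.
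\]
\end{lemma}

\begin{proof}
By scaling we can take $n=1$. Differentiating twice shows that
\[
y_{+}(s):=\sin s\cdot\exp\left(\tau\int_{0}^{s}\sin^{2}s'\,ds'\right)
\]
solves $y''+b_{\tau}y=0$. It satisfies $y_{+}(s+2\pi)=e^{\pi\tau}y_{+}(s)$. The monodromy matrix has determinant~1, so a second solution satisfies $y_{-}(s+2\pi)=e^{-\pi\tau}y_{-}(s)$.

A constant multiple of $y_{+}(\min\{s,s'\})\,y_{-}(\max\{s,s'\})$ is a Green function. It is bounded by $Ce^{-\tau|s-s'|/2}$, and so is its derivative in $s$. This gives the estimates for $y$ and $y'$, and the estimate for $y''$ follows.
\end{proof}

We write $\theta(D_{x})$ for the Fourier multiplier in the variable $x$ with symbol $\theta(\eta)$. Fix $\vartheta\in C^{\infty}_{c}((-2,2))$ equal to~1 near $[-1,1]$, and set
\[
m_{\tau}(\eta):=(1-\eta^{2})\,\vartheta\left(\frac{|\eta|-1}{\tau}\right).
\]
For $|\eta|=1+\tau s$ this symbol equals $-\tau s(2+\tau s)\vartheta(s)$. Hence $m_{\tau}(D_{x}/\xi)$ has norm at most $C_{*}\tau$ on $L^{\infty}$, with $C_{*}$ independent of $\tau\leq 1/8$ and of $\xi>0$. We choose positive numbers $\tau_{i}$ such that
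\begin{equation}
\tau_{1}=\frac{1}{8},\qquad
\tau_{i+1}\leq\frac{\tau_{i}}{2},\qquad
(24+3C_{*})\,\tau_{i+1}\,A(\tau_{i})\leq\frac{1}{2}.
\label{defn:tau}
\end{equation}

Given $j\geq 20$, the number of walls is $S:=j+2$. The scales are
\[
\ep:=\lambda^{-1/(j(2S+2))},\qquad
n_{i}:=\ep^{-2i-2}\quad(0\leq i\leq S),\qquad
\rho:=\lambda^{-4},\qquad
\sigma:=\rho^{j},
\]
and in particular $n_{S}=\lambda^{1/j}$. We set
\[
a_{0}(t,x):=\frac{1}{\lambda^{2}\cosh^{2}(t/\ep^{2})\cosh^{2}(x/\ep)},
\qquad
a_{i}:=a_{i-1}\,b_{\tau_{i}}(n_{i}t)\quad(1\leq i\leq S),
\]
and finally
\[
k_{\lambda}:=a_{S},
\qquad\qquad
h_{\lambda}(q):=\sigma\rho^{2}\,(\partial_{x}^{2j}\chi)(q/\rho).
\]

From now on $c$, $C$, $C_{l}$ and the constants implicit in $O(\cdot)$ and $\approx$ are independent of $\lambda$ and of the point under consideration, and $\lambda$ is large. The definitions give
\begin{equation}
a_{i}\approx a_{0},\qquad
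|D^{l}\log a_{i}|\leq C_{l}n_{i}^{l}\quad(l\geq 1),\qquad
|\partial_{x}\log a_{i}|\leq 2/\ep.
\label{est:a}
\end{equation}
Hence $\|k_{\lambda}\|_{l}\leq C_{l}\lambda^{-2+l/j}$, while $\|h_{\lambda}\|_{j}\leq C\rho^{2}$ and $\|h_{\lambda}\|_{2}\leq C\sigma$.

In $B_{\rho}$ we have $k_{\lambda}\approx\lambda^{-2}$, so that $\|\Delta h_{\lambda}/k_{\lambda}\|_{1}\leq C\lambda^{2}\sigma/\rho=o(\ep)$. Therefore $k:=k_{\lambda}+\Delta h_{\lambda}$ satisfies
\begin{equation}
k=k_{\lambda}(1+O(\ep)),\qquad
|\partial_{x}\log k|\leq 2/\ep+1,\qquad
|D\log k|\leq Cn_{S}.
\label{est:k}
\end{equation}
This proves statement~(1) of Proposition~\ref{prop:trap}.

\subsection{Frequency decomposition}

Assume that statement~(2) fails, so that $\Lambda$-admissible solutions $z$ exist along a sequence $\lambda\to+\infty$. We write $\varphi$ and $h$ for $\varphi_{\lambda}$ and $h_{\lambda}$. A quantity is \emph{negligible} if it is $O(\lambda^{-l})$ for every $l$.

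We multiply $z$ and $\varphi$ by $\chi(q/r)$ and keep the same names. They are now defined in the whole plane, with the same bounds up to constants. The symbols $H$, $E$, $L$, $v$, $\mu$ of Section~\ref{sec:energy} will refer to the pair $(\varphi+h,z)$. The operator $L$ has bounded coefficients in $\re^{2}$.

There is a fixed disc $B_{r_{1}}$ in which $F_{\varphi+h}(z)=0$, $\Delta(\varphi+h)=k$, and both $E$ and $|H_{xx}|$ exceed $1/(2\Lambda)$. Lemma~\ref{lemma:lin} applies in this disc, where $H$, $E$, $v$, $\mu$ are bounded in $C^{3}$. After reducing $r_{1}$, we extend $v$ to a function bounded in $C^{3}(\re^{2})$. Then $Y$ and the coordinates $(t,p)$ are defined everywhere.

The effect of the source is the function
\begin{equation}
f:=F_{\varphi}(z)-F_{\varphi+h}(z)=-E\,\Delta h+O(\sigma\rho),
\label{defn:f}
\end{equation}
which is supported in $B_{\rho}$.

Set $\gamma:=|H_{xx}(0)|\,E(0)^{-1/2}\approx 1$ and $a_{-1}:=a_{0}$. For $0\leq i\leq S$, the height of the $i$-th wall is
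\begin{equation}
\xi_{i}(q):=\frac{\gamma\,n_{i}}{\sqrt{a_{i-1}(q)}}\approx\lambda n_{i}\cosh(t/\ep^{2})\cosh(x/\ep).
\label{defn:xi}
\end{equation}
Let $\psi_{i}$ be a smooth even function, equal to~1 for $|\eta|\leq 1-\tau_{i+1}/4$ and to~0 for $|\eta|\geq 1+\tau_{i+1}/4$. The parts of $z$ below and above the wall are
\[
z_{i}(q):=\left.[\psi_{i}(D_{x}/\xi)z](q)\right|_{\xi=\xi_{i}(q)},
\qquad\qquad
w_{i}:=z-z_{i}.
\]

\begin{lemma}[A priori bounds]\label{lemma:apriori}
In the whole plane we have
\begin{equation}
|D^{l}w_{i}|\leq C\xi_{i}^{\,l-40}\quad(0\leq l\leq 40),
\qquad\qquad
|\partial_{x}^{l}z_{i}|_{2}\leq C_{l}\,\xi_{i}^{\,l}\quad(l\geq 0).
\label{est:apriori}
\end{equation}
\end{lemma}

\begin{proof}
When $\xi$ is constant, these are the standard inequalities of Jackson and Bernstein. The chain rule adds terms of the form
\begin{equation}
\left.[\widetilde{\psi}(D_{x}/\xi)D^{l_{0}}z]\right|_{\xi=\xi_{i}}\cdot D^{l_{1}}\log\xi_{i}\cdots D^{l_{s}}\log\xi_{i},
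\qquad
\widetilde{\psi}=(-\eta\partial_{\eta})^{s}\psi_{i}.
\label{eqn:chain}
\end{equation}
Here $s\geq 1$, the integers $l_{1},\ldots,l_{s}$ are positive, and $l_{0}+\cdots+l_{s}$ is the total order of differentiation.

The symbol $\widetilde{\psi}$ is supported where $||\eta|-1|\leq\tau_{i+1}/4$. Thus the first factor is $O(\xi_{i}^{\,l_{0}-40})$ whenever $D^{l_{0}}$ contains at most 40 derivatives in $t$. By (\ref{est:a}), each other factor is $O(n_{i}^{l_{\nu}})=O(\xi_{i}^{\,l_{\nu}})$. So these terms obey (\ref{est:apriori}) as well.
\end{proof}

By a \emph{symbol} we now mean a smooth function on $\re$, independent of $\lambda$, that is constant outside a compact set. Given $\xi$ and symbols $\theta,\theta',\theta_{s},\ldots$, we write $\Theta:=\theta(D_{x}/\xi)$, and similarly $\Theta',\Theta_{s},\ldots$ A function $g$ is \emph{slow} in a square $Q$ if it is uniformly bounded in $\re^{2}$ and
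\[
|\partial_{x}^{l}g|\leq C_{l}(\ep\xi)^{l}\quad\text{in }Q\qquad\forall l\geq 0.
\]

\begin{lemma}[Localization]\label{lemma:loc}
Let $\xi\geq\lambda$, and let $Q'\subseteq Q$ be concentric squares whose sides differ by at least $c\lambda^{-1/2}$. Let $u$ satisfy $|u|\leq\lambda^{C}$ in $\re^{2}$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $\mathcal{A}$ is one of the operators $\Theta$, $[Y,\Theta]$, $[Y,[Y,\Theta]]$, then $\sup_{Q'}|\mathcal{A}u|\leq C\sup_{Q}|u|$ up to a negligible term.
\item If $g$ is slow in $Q$ and the symbols $\theta$ and $\theta'$ have disjoint supports, then $\Theta(g\,\Theta'u)$ is negligible in $Q'$. In particular, $\Theta g$ is negligible in $Q'$ if $\theta$ vanishes near~0.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a multiple of the identity, $\Theta$ has kernel $\xi\,\phi(\xi(x-x'))$ with $\phi$ in the Schwartz class. Commuting with $Y$ acts on kernels as
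\[
\partial_{t}+v(t,x)\partial_{x}+v(t,x')\partial_{x'}+v_{x}(t,x').
\]
Thus the kernel of $[Y,\Theta]$ is
\[
\frac{v(t,x)-v(t,x')}{x-x'}\,\xi\,\phi_{1}(\xi(x-x'))+v_{x}(t,x')\,\xi\,\phi(\xi(x-x')),
\qquad\phi_{1}(s):=s\phi'(s).
\]
Its two coefficients are bounded in $C^{1}$, so the computation can be repeated once. All three kernels are therefore bounded by $C_{l}\,\xi(1+\xi|x-x'|)^{-l}$ for every $l$. This proves~(1).

By~(1), in proving~(2) we can multiply $g$ by a cutoff supported in $Q$ and equal to~1 on the square halfway between $Q'$ and $Q$. Since $\lambda^{1/2}\leq\ep\xi$, the new function is slow in the whole plane. Let $d>0$ be the distance between the two supports. By Jackson's inequality, $g$ is the sum of a bounded function with frequencies in $[-d\xi/2,d\xi/2]$ and a remainder that is $O(\ep^{l})$ for every $l$. The first part contributes zero, and the second is negligible. The last assertion is the case $u=1$, with $\theta'$ equal to~1 near~0.
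\end{proof}

\subsection{Proof of Proposition~\ref{prop:trap}, statement~(2)}

The main step shows that the part of $z$ above a wall solves the linearized equation. The error is almost quadratic in the part above the previous wall.

\begin{prop}[Decoupling]\label{prop:dec}
Let $1\leq i\leq S$ and $d\in[38,4j]$, and set $\delta:=\lambda^{-d}$ and $\Xi:=\delta^{-1/20}$. If $\|w_{i-1}\|_{2}\leq C\delta$, then
\[
Lw_{i}=f+O(\Xi^{-38})\qquad\text{in }\re^{2}.
\]
\end{prop}

\begin{proof}
Note that $\sigma\leq\delta$ and $\Xi\geq\lambda^{19/10}$. At points where $\xi_{i}\geq\Xi$ we have $f=0$, and the result follows from (\ref{est:apriori}). We therefore fix a point $q_{0}$ with $\xi:=\xi_{i}(q_{0})\leq\Xi$, and we abbreviate
\[
n:=n_{i},\qquad\tau:=\tau_{i+1},\qquad w:=w_{i-1}.
\]

Let $Q$ be the square with center $q_{0}$ and side $1/(\ep n)=\ep/n_{i-1}$. This side is larger than $\lambda^{-1/2}$. By (\ref{est:a}) and (\ref{defn:xi}), in $Q$ we have
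\begin{equation}
|q|\leq C\ep\log\lambda\leq\ep^{1/2},\qquad
a_{i-1}=a_{i-1}(q_{0})(1+O(\ep)),\qquad
\xi_{i-1}\approx\ep^{2}\xi.
\label{est:Q}
\end{equation}

The estimates below hold in squares centered at $q_{0}$, which shrink whenever we use Lemma~\ref{lemma:loc} or a cutoff. The number of these steps does not depend on $\lambda$, so we remove a small fixed fraction of the side each time. Negligible terms are absorbed into $\delta^{2}$.

\paragraph{\textmd{\textit{Linearization at the low frequencies}}}

By (\ref{hp:phi}), (\ref{est:apriori}) and (\ref{est:Q}), every smooth function of $(\varphi,D\varphi,\Delta\varphi,Dz_{i-1},D^{2}z_{i-1})$ is slow in $Q$. This applies to $F_{\varphi}(z_{i-1})$ and to the coefficients of the linearization $L_{0}$ of $F_{\varphi}$ at $z_{i-1}$.

Let $f_{0}$ be minus the derivative of $F_{\varphi}(z_{i-1})$ with respect to $\varphi$ in the direction $h$. It is a combination of $h$, $Dh$, $\Delta h$ with slow coefficients. Since $F_{\varphi}(z)=f$ in $Q$, Taylor's formula gives
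\begin{equation}
f=f_{0}+O(\delta^{2}),
\qquad\qquad
L_{0}w=f_{0}-F_{\varphi}(z_{i-1})+O(\delta^{2}).
\label{eqn:taylor}
\end{equation}
The coefficients of $L-L_{0}$ are $O(\delta)$. Thus, for every symbol,
\begin{equation}
(L-L_{0})\Theta w=O(\delta^{2}).
\label{est:LL0}
\end{equation}

For compactly supported symbols we also have
\begin{equation}
\Theta f_{0}=O(\delta^{2}).
\label{est:f0}
\end{equation}
If $Q$ does not meet $B_{\rho}$, this follows from Lemma~\ref{lemma:loc}. Otherwise $\xi\leq\lambda^{2}$, and the coefficients of $f_{0}$ are slow in $B_{\rho}$ too. In the convolution that defines $\Theta f_{0}$ we move the derivative $\partial_{x}^{2j}$ from $\chi$ to the other factors. This gives $|\Theta f_{0}|\leq C\sigma(\rho\xi)^{2j}\leq C\sigma^{2}$.

\paragraph{\textmd{\textit{The model operator}}}

Let us set
\[
b(t):=b_{\tau_{i}}(nt),\qquad
\bh(t):=\prod_{l=i}^{S}b_{\tau_{l}}(n_{l}t),\qquad
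P:=Y^{2}-\frac{n^{2}}{\xi^{2}}\,\bh(t)\,\partial_{x}^{2}.
\]
From (\ref{defn:tau}) we obtain $\bh\leq 3$ and $|\bh-b|\leq 2(e^{6\tau}-1)\leq 24\tau$. By (\ref{est:k}), (\ref{est:Q}) and the choice of $\gamma$, in $Q$ we have
\[
\frac{kE}{H_{xx}^{2}}=\frac{n^{2}}{\xi^{2}}\,\bh\,(1+O(\ep^{1/2})).
\]
The first order terms in (\ref{eqn:L}) are $O(|Yu|+\ep^{-1}k|u_{x}|)$. With the notation
\[
[u]:=n^{2}|u|+n|Yu|+|Y^{2}u|,
\]
it follows that in $Q$
\begin{equation}
|Lu-H_{xx}(0)Pu|\leq C\ep^{1/2}\left([u]+\frac{n^{2}}{\xi}|u_{x}|+\frac{n^{2}}{\xi^{2}}|u_{xx}|\right).
\label{est:LP}
\end{equation}

\paragraph{\textmd{\textit{Smallness at the resonant frequencies}}}

Choose an integer $s_{*}$, independent of $\lambda$, such that $\ep^{s_{*}/2}n^{2}\leq\delta^{2}$. Choose even symbols $\theta_{0},\ldots,\theta_{s_{*}}$ supported where $||\eta|-1|\leq\tau$, equal to~1 where $||\eta|-1|\leq\tau/2$, and such that $\theta_{s-1}=1$ near the support of $\theta_{s}$. Let $u_{s}:=\Theta_{s}w$, so that $u_{s}=\Theta_{s}u_{s-1}$.

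We claim the following. If $[u_{s-1}]\leq M$ in one of our squares, with $M\geq\delta^{2}$, then in a smaller square
\begin{equation}
[u_{s}]\leq CM',\qquad\text{where }M':=\ep^{1/2}M+\delta^{2}.
\label{est:claim}
\end{equation}

The supports of $\theta_{s}$ and $1-\theta_{s-1}$ are disjoint. From (\ref{est:LL0}), Lemma~\ref{lemma:loc}, (\ref{eqn:taylor}) and (\ref{est:f0}) we deduce that
\[
\Theta_{s}Lu_{s-1}=\Theta_{s}L_{0}w+O(\delta^{2})=O(\delta^{2}).
\]
On $u_{s-1}$, the operator $\xi^{-l}\partial_{x}^{l}$ coincides with a multiplier with compactly supported symbol. Hence $n^{2}\xi^{-l}|\partial_{x}^{l}u_{s-1}|\leq CM$ for $l=1,2$, and (\ref{est:LP}) yields $\Theta_{s}Pu_{s-1}=O(M')$. Next,
\[
[P,\Theta_{s}]=[Y^{2},\Theta_{s}]=2[Y,\Theta_{s}]Y+[Y,[Y,\Theta_{s}]],
\]
and by Lemma~\ref{lemma:loc} this operator applied to $u_{s-1}$ gives $O(M/n)$. We conclude that
\begin{equation}
Pu_{s}=O(M'),\qquad\qquad[u_{s}]\leq CM.
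\label{est:Pus}
\end{equation}

Let $T:=m_{\tau}(D_{x}/\xi)$. The frequency support of $u_{s}$ implies that $\xi^{-2}\partial_{x}^{2}u_{s}=Tu_{s}-u_{s}$, and hence
\begin{equation}
(Y^{2}+n^{2}b)u_{s}=Pu_{s}+n^{2}(b-\bh)u_{s}+n^{2}\,\bh\,Tu_{s}.
\label{eqn:hill}
\end{equation}
Let $\zeta$ be a cutoff supported in a smaller square and equal to~1 in a still smaller one, with $|D^{l}\zeta|\leq C(\ep n)^{l}$ for $l\leq 2$. By (\ref{est:Pus}) we have $[Y^{2},\zeta]u_{s}=O(\ep M)$. Compared with the kernel of $T$, the kernel of $[\zeta,T]$ has the extra factor $\zeta(t,x)-\zeta(t,x')$. So on the support of $\zeta$ we have $n^{2}[\zeta,T]u_{s}=O(\ep nM/\xi)=O(\ep M)$.

Multiplying (\ref{eqn:hill}) by $\zeta$, we find that
\[
\sup\left|(Y^{2}+n^{2}b)(\zeta u_{s})\right|\leq CM'+(24+3C_{*})\,\tau\,n^{2}\sup|\zeta u_{s}|.
\]
Along each of its integral curves, $Y$ is the derivative with respect to $t$. We apply Lemma~\ref{lemma:block} on each curve, and by (\ref{defn:tau}) we obtain
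\[
\sup\,[\zeta u_{s}]\leq CM'+\frac{1}{2}\sup\,[\zeta u_{s}].
\]
This proves (\ref{est:claim}).

Starting from $[u_{0}]\leq Cn^{2}$, after $s_{*}$ steps we reach $[u_{*}]\leq C\delta^{2}$, where $u_{*}:=u_{s_{*}}$. As above, each derivative in $x$ of $u_{*}$ or $\partial_{t}u_{*}$ costs a factor $\xi$. Using the identities
\[
\partial_{t}=Y-v\partial_{x},
\qquad
\partial_{t}^{2}=Y^{2}-2v\,\partial_{x}\partial_{t}-v^{2}\partial_{x}^{2}-(Yv)\partial_{x},
\]
we deduce that
\begin{equation}
|D^{l}u_{*}|\leq C\xi^{l}\delta^{2}\qquad(0\leq l\leq 2).
\label{est:gap}
\end{equation}

\paragraph{\textmd{\textit{Separation of the two sides of the wall}}}

Write $1=\theta_{-}+\theta_{s_{*}}+\theta_{+}$, with $\theta_{-}$ supported where $|\eta|\leq 1-\tau/2$ and $\theta_{+}$ supported where $|\eta|\geq 1+\tau/2$. Let $\Psi:=\psi_{i}(D_{x}/\xi)$, and let $\equiv$ denote equality up to $O(\xi^{2}\delta^{2})$.

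By Lemma~\ref{lemma:loc}, both $\Psi L_{0}\Theta_{+}w$ and $(1-\Psi)L_{0}\Theta_{-}w$ are negligible. Moreover $(1-\Psi)w=\Theta_{+}w+(1-\Psi)u_{*}$. Thus (\ref{est:LL0}) and (\ref{est:gap}) give
\[
L(1-\Psi)w\equiv L_{0}\Theta_{+}w\equiv(1-\Psi)L_{0}\Theta_{+}w\equiv(1-\Psi)L_{0}w\equiv f.
\]
The last step uses (\ref{eqn:taylor}), (\ref{est:f0}), and the fact that $F_{\varphi}(z_{i-1})$ is slow. The derivatives of $z_{i-1}$ up to order two are slow as well. So we can replace $w$ by $z$ on the left, and obtain $L(1-\Psi)z\equiv f$.

At the point $q_{0}$, the derivatives up to order two of $w_{i}$ and of $(1-\Psi)z$ differ by terms of the form (\ref{eqn:chain}). There $\widetilde{\psi}=\widetilde{\psi}\,\theta_{s_{*}}$, so that $z$ can be replaced by $u_{*}$ with a negligible error. By (\ref{est:gap}) these terms are $O(\xi^{2}\delta^{2})$. In conclusion,
\[
|Lw_{i}(q_{0})-f(q_{0})|\leq C\xi^{2}\delta^{2}\leq C\Xi^{-38}.
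\qedhere
\]
\end{proof}

We can now complete the proof of Proposition~\ref{prop:trap}.

\paragraph{\textmd{\textit{Energy of the trapped part}}}

Assume the hypotheses of Proposition~\ref{prop:dec}, and let $\ell:=\log\Xi$. We use the coordinates $(t,p)$, which satisfy $|x-p|\leq C|t|$ and $J=1+O(|t|)$ near the origin. Consider the rectangles
\[
\mathcal{R}':=\{|t|\leq\ep^{2}\ell,\ |p|\leq\ep\ell\},
\qquad
\mathcal{R}:=\{|t|\leq\ep^{2}(\ell+1),\ |p|\leq\ep(\ell+1)\}.
\]
Since $\ep\ell\to 0$, they lie in $B_{r_{1}}$, and $|x-p|\leq\ep$ in $\mathcal{R}$. By (\ref{defn:xi}) we have $\xi_{i}\geq c\lambda\Xi$ outside $\mathcal{R}'$, and therefore
\begin{equation}
|w_{i}|_{2}\leq C(\lambda\Xi)^{-38}\qquad\text{outside }\mathcal{R}'.
\label{est:outside}
\end{equation}

Let $W$ be the product of $w_{i}$ and a cutoff that equals~1 on $\mathcal{R}'$, is supported inside $\mathcal{R}$, and is $O(\ep^{-4})$ in $C^{2}$. From (\ref{eqn:L-p}), Proposition~\ref{prop:dec} and (\ref{est:outside}) we get
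\begin{equation}
\partial_{t}(\alpha W_{t})-\partial_{p}(\beta W_{p})=J\mu f+O(\Xi^{-38}).
\label{eqn:W}
\end{equation}

In $\mathcal{R}$ we have $\alpha\approx 1$ and $\beta\approx k\geq c\lambda^{-2}\Xi^{-4}\geq c\,\Xi^{-6}$. By (\ref{est:k}), Lemma~\ref{lemma:energy} applies with $A=3/(2\ep)$, and its exponential factor is at most $e^{3(\ell+1)}=e^{3}\Xi^{3}$. The function $f$ is $O(\sigma)$, and it is supported where $|t|\leq\rho$ and $|p|\leq R\rho$, for a suitable constant $R$. The energy vanishes at both ends of $\mathcal{R}$. Starting from the nearer end, we obtain
\begin{gather}
\En(p)\leq C(\Xi^{6}\sigma+\Xi^{-32})\qquad\text{for every }p,
\label{est:E-all}\\
\En(p)\leq C\,\Xi^{-32}\qquad\text{for }|p|\geq R\rho.
\label{est:E-out}
\end{gather}
Integrating $W_{t}$ with respect to $t$ also shows that $|W(t,p)|\leq C\En(p)$.

\paragraph{\textmd{\textit{Iteration over the walls}}}

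Suppose in addition that $d\leq 2j$, so that $\sigma\leq\delta^{2}=\Xi^{-40}$. Then (\ref{est:outside}) and (\ref{est:E-all}) give $\|w_{i}\|_{0}\leq C\Xi^{-32}$, while $\|w_{i}\|_{40}\leq C$ by (\ref{est:apriori}). By interpolation,
\[
\|w_{i}\|_{2}\leq C\|w_{i}\|_{0}^{19/20}\|w_{i}\|_{40}^{1/20}\leq C\,\Xi^{-30}=C\delta^{3/2}.
\]

By (\ref{est:apriori}) we start with $\|w_{0}\|_{2}\leq C\lambda^{-38}$. At each wall we can replace the exponent $d$ by $\min\{3d/2,2j\}$. After $j$ walls we have $\|w_{j}\|_{2}\leq C\lambda^{-2j}$, and one more wall gives $\|w_{j+1}\|_{2}\leq C\lambda^{-3j}$.

We now take $i=S=j+2$ and $d=3j$. In this case $\Xi^{-32}=\sigma^{6/5}\leq\sigma\rho^{4}$, and (\ref{est:E-out}) becomes
\begin{equation}
|W(t,p)|+\En(p)\leq C\sigma\rho^{4}\qquad\text{for }|p|\geq R\rho.
\label{est:W-out}
\end{equation}
On the support of $f$ we have $\beta\approx\lambda^{-2}$. Applying Lemma~\ref{lemma:energy} from $p_{1}=-R\rho$ across the strip $|p|\leq R\rho$, and using (\ref{est:W-out}) elsewhere, we obtain
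\begin{equation}
\En(p)\leq C\sigma\lambda\rho^{3/2}\qquad\text{for every }p.
\label{est:W-in}
\end{equation}

\paragraph{\textmd{\textit{The source emits a wave}}}

Let $\alpha_{0}$, $\beta_{0}$, $v_{0}$ be the values of $\alpha$, $\beta$, $v$ at the origin, and let $\omega:=(\beta_{0}/\alpha_{0})^{1/2}\approx 1/\lambda$. Fix $\zeta,\Gamma\in C^{\infty}_{c}(\re)$ such that $\zeta(s)=1$ and $\Gamma(s)=s^{2j+2}$ for $|s|\leq R+1$. We test (\ref{eqn:W}) against the truncated traveling wave
\[
\Phi(t,p):=\zeta\left(\frac{p}{\rho}\right)\Gamma\left(\frac{p-\omega t}{\rho}\right),
\]
which is supported where $|p|\leq C\rho$ and $|t|\leq C\lambda\rho$. After integrating by parts we find
\begin{equation}
\iint J\mu f\,\Phi\,dt\,dp=I_{1}+I_{2}+O(\sigma\rho^{4}),
\label{eqn:test}
\end{equation}
where
\begin{align*}
I_{1}&:=\iint W\,(\alpha_{0}\Phi_{tt}-\beta_{0}\Phi_{pp})\,dt\,dp,\\
I_{2}&:=\iint\left((\beta-\beta_{0})W_{p}\Phi_{p}-(\alpha-\alpha_{0})W_{t}\Phi_{t}\right)dt\,dp.
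\end{align*}

The function $\alpha_{0}\Phi_{tt}-\beta_{0}\Phi_{pp}$ vanishes for $|p|\leq R\rho$. It is $O((\lambda\rho)^{-2})$, and its support has area $O(\lambda\rho^{2})$. Hence $I_{1}=O(\sigma\rho^{4})$ by (\ref{est:W-out}).

By (\ref{est:k}), on the support of $\Phi$ the ratios $\alpha/\alpha_{0}$ and $\beta/\beta_{0}$ are $1+O(n_{S}\lambda\rho)=1+O(\lambda^{-2})$. For each $p$, the norm of $|\Phi_{t}|+\sqrt{\beta}\,|\Phi_{p}|$ in $L^{2}(dt)$ is $O((\lambda\rho)^{-1/2})$. From (\ref{est:W-in}) we deduce that
\[
|I_{2}|\leq C\lambda^{-2}\cdot\rho\cdot\sigma\lambda\rho^{3/2}\cdot(\lambda\rho)^{-1/2}=C\lambda^{-3/2}\sigma\rho^{2}.
\]
Thus the right-hand side of (\ref{eqn:test}) is $o(\sigma\rho^{2})$.

On the left-hand side we go back to the coordinates $(t,x)$, where $J\,dp=dx$, and we rescale $q=\rho(t',x')$. On the support of $f$ we have
\[
\frac{p-\omega t}{\rho}=x'-v_{0}t'+o(1).
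\]
By (\ref{defn:f}), the left-hand side equals $-\mu(0)E(0)\,\sigma\rho^{2}\,(I_{0}+o(1))$, with
\[
I_{0}:=\iint(\Delta\partial_{x}^{2j}\chi)(t',x')\,(x'-v_{0}t')^{2j+2}\,dt'\,dx'
=(2j+2)!\,(1+v_{0}^{2})\iint\chi.
\]
Both $I_{0}$ and $|\mu(0)|E(0)$ are bounded away from zero. Hence (\ref{eqn:test}) is false for large $\lambda$. This contradiction proves Proposition~\ref{prop:trap}, and with it Theorem~\ref{thm:main}.
\hfill$\Box$

\section{Proof of Corollaries}\label{sec:cor}

\paragraph{\textmd{\textit{Proof of Corollary~\ref{cor:point}}}}

Apply Theorem~\ref{thm:main} with $Z=\{0\}$. A residual subset of $\M(Z)$ is dense, so it contains functions arbitrarily close to $\varphi=0$.
\hfill$\Box$

\paragraph{\textmd{\textit{Proof of Corollary~\ref{cor:set}}}}

Take $\varphi$ as in Theorem~\ref{thm:main}. Statement~(2) excludes embeddings near the points of $Z$. At every other point $K<0$, and a smooth local embedding exists by the classical theorem for nonvanishing curvature (see~\cite{HH}).
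\hfill$\Box$

\paragraph{\textmd{\textit{Proof of Corollary~\ref{cor:graph}}}}

Apply Theorem~\ref{thm:main} with $Z=\{0\}$, once with $E_{0}\equiv 1$ and once with $E_{0}(y)=(1+|y|^{2})^{2}$. Choose $\varphi$ in the intersection of the two residual sets, and set $\kappa:=-\Delta\varphi$.
\hfill$\Box$

\end{document}
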